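\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}\newtheorem{dfnz}[teo]{Definition}
\theoremstyle{remark}\newtheorem{Remark}[teo]{Remark}
\def\R{\mathbb R}\def\Y{\mathbb Y}\def\eps{\varepsilon}
\def\LL{\mathcal L}\def\DD{\mathcal D}\def\TT{\mathcal T}\def\gen{\mathfrak g}
\def\S{\Sigma}\def\G{\Gamma}
\def\spt{\operatorname{spt}}\def\dist{\operatorname{dist}}\def\div{\operatorname{div}}

\begin{document}
\title{Motion by Mean Curvature of Surface Clusters:\\
Multiplicity One and Regularity of the Triple Line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for a compact cluster of surfaces moving by mean curvature in $\R^3$, every tangent flow at the first singular time is a smooth shrinking cluster of multiplicity one, provided the triple line is chord--arc at the parabolic scale. If the triple line stays in a compact family of embedded $C^1$ curves, no singularity forms on it. Nothing is assumed on the curvature of the surfaces or on the speed of the line.
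\end{abstract}

\section{Introduction}

We study the first singular time of the motion by mean curvature of a \emph{cluster} in $\R^3$. This is a system of surfaces which separate finitely many phases and meet in threes, at $120$ degrees, along a curve called the \emph{triple line}. The evolution is the gradient flow of the area. It is the basic model of grain growth in a polycrystal, and the curvature flow of planar networks is its simplified version.

In the plane, after the short time existence theorem of~\cite{BR}, A.~Magni, C.~Mantegazza and M.~Novaga~\cite{MMN} showed that a triod cannot become singular while its three curves have lengths bounded away from zero. The decisive step is that blow--up limits have multiplicity one. We refer to~\cite{MNPS} for the later theory. In space, short time existence is proved in~\cite{Fr,DGK,SW}, and there are regularity theorems for flows which are already close to three half--planes of multiplicity one~\cite{SW,ST}. We know of no description of the blow--ups of a general cluster, and the planar proof of multiplicity one, an isoperimetric estimate for curves, does not apply.

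Our aim is to show that in space, too, the junction controls the flow. The lower bound on the lengths is replaced by the following condition. We say that a curve $\G$ is \emph{$(K,r)$--regular} in a set $U$ if, for every $x\in\G\cap U$, the set $\G\cap B_r(x)$ is contained in an arc $\gamma:[-Kr,Kr]\to\G$, parametrized by arclength, with
$$\gamma(0)=x,\qquad|\gamma(s)-\gamma(s')|\geq|s-s'|/K.$$
Let $\S_t$, $t\in[0,T)$, be a smooth flow of compact clusters with triple line $\G_t$, and let $T<\infty$.

\begin{teo}\label{main1}
Suppose that, for some $K\geq1$ and all $t$ close to $T$, the triple line $\G_t$ is $(K,\sqrt{T-t}/K)$--regular in a fixed neighborhood of $x_0$. Then every nonempty tangent flow at $(x_0,T)$ is a smooth self--similarly shrinking cluster of multiplicity one, and the rescaled flows converge to it smoothly.
\end{teo}

The constant $K$ is arbitrary, and the triple line may shrink to a point at the parabolic rate, as in the lens of~\cite{BHM}. If it does not degenerate at all, we obtain the three--dimensional form of the regularity theorem of~\cite{MMN}.

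\begin{teo}\label{main2}
Suppose that for every $\eps>0$ there is $r>0$ such that $\G_t$ is $(1+\eps,r)$--regular in $\R^3$ for all $t<T$. This holds, for instance, if the curves $\G_t$ stay in a compact family of $C^1$ embeddings. Then $\S_t$ converges smoothly, as $t\to T$, in a neighborhood of the set $\G_T$ of accumulation points of $\G_t$. Thus all the singularities at time $T$ are at positive distance from the triple line, and they are modelled on smooth embedded shrinkers of multiplicity one.
\end{teo}

The proof has three ingredients. First, the chord--arc condition gives a trace inequality for the normals, which forces multiplicity one along the triple line on the time slices with small dissipation. Second, the speed of the line is not controlled, so it could visit the blow--up region only between such slices. We exclude this by showing that a line which sweeps out a definite area must dissipate a definite amount of it. Third, we rule out multiple sheets far from the line by a monotonicity formula for the harmonic extensions of solutions of the heat equation on the cluster (Proposition~\ref{energy}). The formula holds because the $120$ degrees condition makes all the terms on the triple line cancel.

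\medskip

When there is no triple line, Theorem~\ref{main1} is T.~Ilmanen's multiplicity one conjecture~\cite{I1} at the first singular time. It was proved by R.~Bamler and B.~Kleiner~\cite{BK}, and another proof has recently appeared in~\cite{X}. From~\cite{X} we take the idea of using the extension energy of a function which alternates between the sheets, and we claim no novelty in that case. Our use of Reilly's formula follows~\cite{CW}, and our Gauss--Bonnet estimate is modelled on~\cite{I1}. The rigidity argument of Section~4 uses ideas of S.~Brendle~\cite{Br} and of B.~White's work on flows with prescribed boundary~\cite{W2}. We point out that we do not treat quadruple points, nor triple lines which approach each other faster than the parabolic rate.

\section{Definitions and Preliminary Results}

\begin{dfnz}
A \emph{cluster} is a closed set $\S\subset\R^3$ whose complement is divided into disjoint open \emph{phases} $E_1,\dots,E_N$. Near each of its points, $\S$ is either a smooth surface separating two distinct phases, or the union of three smooth surfaces which meet at $120$ degrees along their common boundary and separate three distinct phases. The points of the second kind form the triple line $\G$. The \emph{interfaces} $\partial E_a\cap\partial E_b$ are surfaces with boundary in $\G$, and the \emph{genus} of $\S$ is the sum of their genera. A \emph{flow} is a smooth family of clusters whose interfaces move with normal velocity $\vec H$.
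\end{dfnz}

We write $\mu_t$ for the area measure, $\nu$ for a unit normal, $A=\nabla\nu$, $H=\operatorname{tr}A$ and $\kappa=\det A$. The symbols $\nabla$ and $D$ denote tangential and ambient derivatives. The outer conormals along $\G$ are $\eta_1,\eta_2,\eta_3$. By ``a $\Y$'' we mean three half--planes of multiplicity one meeting at $120$ degrees along a line through the origin.

Since $\sum\eta_i=0$, the first variation has no term on $\G$, and
\begin{equation}\label{brakke}
\frac d{dt}\int\varphi\,d\mu_t=\int\bigl(-\varphi H^2+\langle D\varphi,\vec H\rangle\bigr)\,d\mu_t .
\end{equation}
So Huisken's monotonicity formula~\cite{Hu} holds, with its usual consequences~\cite{I1,W3}. For a compact flow, the area ratios are bounded, $\mu_t(B_r(x))\leq\Lambda r^2$, and the genus $\gen$ is constant. The Gaussian density $\Theta$ is upper semicontinuous under limits of points and flows, and equals $3/2$ on the triple line. Every \emph{blow--up sequence}
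$$\S^j_t=\lambda_j^{-1}\bigl(\S_{T+\lambda_j^2t}-x_0\bigr),\qquad\lambda_j\to0,$$
subconverges to a tangent flow $\sqrt{-t}\,V$. Here $V$ is an integral varifold with $\vec H+x^\perp/2=0$, and
\begin{equation}\label{diss}
\int_a^b\int_{\S^j_t\cap B_R}\Bigl|\vec H+\frac{x^\perp}{2|t|}\Bigr|^2\to0\qquad\text{for all $a<b<0$ and $R>0$.}
\end{equation}
By~\eqref{brakke} and~\eqref{diss}, the measures converge locally uniformly in $t<0$. In any time interval of fixed length we can choose \emph{good times}, at which the inner integral in~\eqref{diss} tends to zero for every $R$. At good times the slices converge as varifolds.

We now state three known results.

\begin{teo}[White~\cite{W1}, Schulze--White~\cite{SW}]\label{reg}
If a sequence of flows converges weakly to a static plane of multiplicity one, or to a static $\Y$, then the convergence is smooth.
\end{teo}

The estimates behind this theorem come from a point selection and Schauder theory in backward parabolic neighborhoods, so they hold up to the final time. We also use its two usual consequences. A weakly convergent sequence of flows converges smoothly near any point where the limit has one of these tangent flows. If a flow has one of these tangent flows at $(x_0,T)$, it converges smoothly near $x_0$ as $t\to T$.

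\begin{lemma}[Ilmanen~{\cite[Section~4]{I1}}]\label{ilm}
Let $M^j$ be smooth surfaces, properly embedded in an open set, with bounded area ratios and locally bounded $\int|A|^2$. Suppose that $\int|\vec H+\sigma x^\perp/2|^2\to0$ locally, where $\sigma\in\{0,1\}$. Then any varifold limit is a smooth embedded surface with locally constant integer multiplicity.
\end{lemma}

Ilmanen states this for blow--ups of complete flows, but his argument is local and uses only these hypotheses. Outside the discrete set where $|A|^2$ concentrates, Simon's lemma splits $M^j$ into disjoint discs. Their limits are smooth by Allard's theorem, and are disjoint or equal by the maximum principle. The remaining isolated points are removable.

\begin{lemma}[Colding--Minicozzi~\cite{CM}]\label{cm}
Let $S_j$ be smooth shrinkers, properly embedded in $B_{R_j}$ with $R_j\to\infty$, with bounded area ratios and locally bounded $\int|A|^2$. If they converge as sets to a connected smooth shrinker $S$, the convergence is smooth and of multiplicity one.
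\end{lemma}

Indeed, by~\cite{CS} the convergence is smooth outside a discrete set. Two distinct sheets would give a positive Jacobi field there. Since points have zero capacity, $S$ would be stable for the Gaussian area, and the test function $1$ shows that it is not. With one sheet, Allard's theorem applies.

\medskip

We start with the analysis of single time slices.

\begin{lemma}\label{gb}
Let $R\geq1$. If $\S$ has area ratios at most $\Lambda$ and genus at most $\gen$, and $\G$ is $(K,r)$--regular in $B_{R+2}$, then
$$\int_{\S\cap B_R}|A|^2\leq C+C\int_{\S\cap B_{R+1}}H^2,\qquad C=C(R,\Lambda,\gen,K,r).$$
\end{lemma}
\begin{proof}
For almost every $s\in(R,R+1)$ the sphere $\partial B_s$ is transversal to the interfaces and meets $\G$ transversally in $n(s)$ points. We apply the Gauss--Bonnet theorem to each interface in $\overline B_s$ and add. The three geodesic curvatures along $\G$ cancel, and there are $3n(s)$ corners. The curves $\S\cap\partial B_s$ have curvature $|k|\leq(1+|A|)/|\nabla|x||$ in $\R^3$.

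At most $3n(s)$ boundary circles have a corner, and at most $C$ are components of $\G$. By Fenchel's theorem there are at most $\frac1{2\pi}\int|k|$ others. As $|A|^2=H^2-2\kappa$, we get
$$\int_{\S\cap B_s}|A|^2\leq\int_{\S\cap B_s}H^2+C(1+n(s))+4\int_{\S\cap\partial B_s}\frac{1+|A|}{|\nabla|x||}.$$
Multiply by $2(R+1-s)$ and integrate in $s$. The integral of $n$ is at most the length of $\G\cap B_{R+1}$, which is bounded. With $\varphi=\min\{1,(R+1-|x|)_+\}$, the coarea formula gives
$$\int\varphi^2|A|^2\leq\int_{\S\cap B_{R+1}}H^2+C+8\int\varphi(1+|A|),$$
and we conclude by Young's inequality.
\end{proof}

\begin{dfnz}
A sequence of clusters $\S^j$ is \emph{admissible} if it has bounded area ratios and genus, $\G^j$ is $(K,r_j)$--regular in $B_{R_j}$ with $R_j\to\infty$ and $\inf r_j>0$, and, for a fixed $\sigma\in\{0,1\}$,
$$\int_{\S^j\cap B_R}|\vec H+\sigma x^\perp/2|^2\to0\qquad\text{for every $R$.}$$
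Passing to a subsequence, we always assume that $\S^j\to V$ as varifolds and that $\G^j\to\G^\infty$ as closed sets.
\end{dfnz}

By Lemmas~\ref{gb} and~\ref{ilm}, outside $\G^\infty$ the varifold $V$ is a smooth embedded surface with locally constant multiplicity.

\begin{lemma}\label{flat}
Let $\S^j$ be admissible with $\sigma=0$, $r_j\to\infty$ and $0\in\G^j$. If $\int_{\S^j\cap B_R}|A|^2\to0$ for every $R$, then $V$ is a $\Y$.
\end{lemma}
\begin{proof}
Let $\gamma_j$ be the arc through $0$ given by the regularity of $\G^j$. We first show that the normals are almost constant along it. Let $M$ be one of the three interfaces adjacent to $\gamma_j$, let $f$ be a coordinate of its normal, and fix $J=[-l,l]$. For a regular value $c$ of $f$ and of $f|_{\partial M}$, let $\lambda(c)$ be the length of $\{f=c\}\cap B_{2l}$.

Follow a level curve starting at $\gamma_j(s)$, with $s\in J$. If it ends at $\gamma_j(s')$ before leaving $B_{2l}$, its length is at least $|s-s'|/K$, and we associate to it the part of $J$ between $s$ and $s'$. If it leaves $B_{2l}$, its length is at least $l$, and we associate to it $[s,l]$. On $J$, the indicator of $\{f\circ\gamma_j>c\}$ has the same jumps as the sum modulo two of the indicators of these intervals. Hence one of the sets $\{f\circ\gamma_j>c\}$ and $\{f\circ\gamma_j<c\}$ has measure at most $2K\lambda(c)$ in $J$. Integrating in $c$, for a median $c_j$ we find
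$$\int_J|f\circ\gamma_j-c_j|\,ds\leq2K\int_{M\cap B_{2l}}|A|\to0 .$$
So, along a subsequence, the three normals converge to constants in $L^1_{\rm loc}(ds)$. They determine the tangent of $\gamma_j$ and the conormals. Thus $\gamma_j'\to e$ in $L^1_{\rm loc}$ for a unit vector $e$, we have $\G^\infty=\R e$, and the limit conormals define a $\Y$ with this axis, which we call $Y$.

Let $z=\langle x,e\rangle$ and let $D_R$ be the disc of radius $R$ in $e^\perp$. We slice $\S^j$ by the discs $D_{3R}+ce$, $|c|<R$. By the area and coarea formulas there is $\eps_j\to0$ such that, for $c$ outside a set of measure $o(1)$, the following holds. The slice is transversal, it contains exactly one point of $\G^j$, the normals and conormals at this point are $o(1)$--close to those of $Y$, and the integral of $|A|$ over the slice is at most $\eps_j$. In particular $\nu$ oscillates by at most $\eps_j$ on each curve of the slice.

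The three curves which start on $\G^j$ are then $C^1$--close to the three radii cut by $Y$. Suppose that another curve has a point with $|\nabla z|\geq\sqrt{\eps_j}$. Its tangent $\nu\times e/|\nu\times e|$ is almost constant, so it is almost a chord of the disc. It does not cross the three radii, so it stays at distance $3R/2-o(1)$ or more from the center. Hence $|\nabla z|<\sqrt{\eps_j}$ on all the other curves which meet $D_R+ce$.

For $\varphi\in C^1_c(D_R\times(-R,R))$ put $F_j(c)=\int_{\S^j\cap\{z=c\}}\varphi|\nabla z|$. The first variation formula with the fields $h(z)\varphi e$ bounds the total variation of $F_j$ by $\int(|D\varphi|+|\varphi H|)\leq C$. So $F_j$ is bounded, and the exceptional levels contribute $o(1)$ to $\int F_j\,dc=\int\varphi|\nabla z|^2$. The region where $|\nabla z|<\sqrt{\eps_j}$ contributes $O(\eps_j)$. In the limit,
$$\int\varphi\,|e^\top|^2\,dV=\int_Y\varphi .$$
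Therefore $V$ contains $Y$ with multiplicity one. Any other component of the embedded surface $\spt V\setminus\R e$ would be orthogonal to $e$, hence a punctured plane, and it would intersect $Y\setminus\R e$. So $V=Y$.
\end{proof}

\begin{prop}\label{cones}
For an admissible sequence, every tangent cone of $V$ at a point of $\G^\infty$ is a $\Y$. If moreover $\sigma=0$, $r_j\to\infty$ and $\G^\infty\neq\emptyset$, then $V$ is a translate of a $\Y$.
\end{prop}
\begin{proof}
By a diagonal argument, a tangent cone at $y\in\G^\infty$ is the limit of an admissible sequence with $\sigma=0$, $r_j\to\infty$ and $0\in\G^j$. By Lemma~\ref{gb} we may assume that the measures $|A|^2\mu^j$ converge. If $y$ is not an atom of their limit, the diagonal sequence can be chosen to satisfy Lemma~\ref{flat}. So the first claim holds at all but countably many points of $\G^\infty$, for every admissible sequence.

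Now suppose that $V$ is a cone, $\sigma=0$, $r_j\to\infty$ and $0\in\G^j$. Then $\G^\infty$ is a bi--Lipschitz image of $\R$. The density of $V$ is $3/2$ on a dense subset of $\G^\infty$, is an integer outside $\G^\infty$, and is constant along rays. Hence $\G^\infty$ is a cone, so it consists of two rays, and the tangent cones along them are $\Y$'s.

Let $p,q\in S^2$ be their directions. The link of $V$ consists of great circles and geodesic arcs with ends in $\{p,q\}$, which are disjoint outside $\{p,q\}$. Exactly three arcs leave $p$, with multiplicity one and at $120$ degrees. None returns to $p$, because no two of them leave in opposite directions. So all three end at $q$, and $q=-p$. Any further great circle would meet them. Thus $V$ is a $\Y$.

This proves the first claim at every point. In the situation of the second claim it also applies to the tangent cones of $V$ at infinity. Then $V$ has density $3/2$ both at infinity and at a point $y\in\G^\infty$, so by monotonicity it is a cone about $y$.
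\end{proof}

We now turn to the motion of the triple line.

\begin{lemma}\label{persist}
Given $\Lambda,\gen,K$ there is $\eps>0$ with the following property. Let $\S_t$ be a flow on $I=(t_0-r^2/\eps^2,t_0+r^2/\eps^2)$, with area ratios at most $\Lambda$ and genus at most $\gen$. Suppose that $y\in\G_{t_0}$, that $\G_t$ is $(K,r/\eps)$--regular in $B_{r/\eps}(y)$ for $t\in I$, and that
$$\int_I\int_{\S_t\cap B_s(y)}H^2\leq\eps s^2\qquad\text{for all }s\leq r/\eps .$$
Then $\G_t$ meets $\overline B_r(y)$ for every $t\in[t_0-r^2,t_0]$.
\end{lemma}
\begin{proof}
Call a radius $s$ \emph{persistent} if $\G_t$ meets $\overline B_s(y)$ for all $t\in[t_0-s^2,t_0]$. Small radii are persistent, as the flow is smooth. So, if $r$ is not persistent, some $s\leq r/2$ is persistent while $2s$ is not. Take a sequence of counterexamples with $\eps\to0$, and rescale so that $s=1$ and $(y,t_0)=(0,0)$.

The integral of $H^2$ tends to zero on compact sets of space--time. By~\eqref{brakke}, the flows subconverge to a static varifold $V$. Suitable slices with $t\in[-1,0]$ form an admissible sequence with $\sigma=0$ and $r_j\to\infty$, and their triple lines meet $\overline B_1$. By Proposition~\ref{cones}, $V$ is a translate of a $\Y$, and by Theorem~\ref{reg} the convergence is smooth. The axis of $V$ contains $0$, because $0\in\G^j_0$. Hence the radius $2$ is persistent for large $j$, a contradiction.
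\end{proof}

The next lemma is an instance of Ilmanen's localized avoidance principle~\cite{I2}.

\begin{lemma}\label{conn}
Let $S\subset\R^3$ be a closed set which is locally a smooth surface or a smooth triple junction, and suppose that $\vec H+x^\perp/2=0$ on it. Then $S$ is connected, and it meets $\overline B_2$ if it is not empty.
\end{lemma}
\begin{proof}
A function with nonzero gradient has no local minimum on $S$ at a junction point, since a $\Y$ lies in no half--space. Also $(\Delta-\frac12\langle x,\nabla\cdot\rangle)|x|^2=4-|x|^2$ on the smooth part. So every component of $S$ meets $\overline B_2$.

Suppose that $S',S''$ are two components. Put $u=16|t|-|x|^2$ and
$$Z(x,y,t)=\log|x-y|^2-\log u(x,t)-\log u(y,t),\qquad x\in\sqrt{|t|}\,S',\quad y\in\sqrt{|t|}\,S'',$$
on the set where both values of $u$ are positive. The spatial minimum of $Z$ is attained, and by scaling it equals $\mathrm{const}-\log|t|$. So $\partial_tZ=1$ along the flows at a minimizing pair for $t=-1$.

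Let $\omega=(x-y)/|x-y|$. One checks that $u(x)D_xZ$ and $u(y)D_yZ$ are nonzero and are exchanged by the reflection across $\omega^\perp$. So $x$ and $y$ are smooth points, and this reflection maps an orthonormal tangent frame at $x$ to one at $y$. In the corresponding normal coordinates, $(\partial_t-\Delta)u=-12$ gives
$$\Bigl(\partial_t-\sum_i(\partial_{x_i}+\partial_{y_i})^2\Bigr)Z=\frac{8|\omega^\top|^2}{|x-y|^2}-\frac{|\nabla u(x)|^2}{u(x)^2}-\frac{|\nabla u(y)|^2}{u(y)^2}+\frac{12}{u(x)}+\frac{12}{u(y)}.$$
At the minimum, $|\nabla u|/u=2|\omega^\top|/|x-y|$ at both points, so the first three terms cancel. Hence $\partial_tZ\geq24/16>1$, a contradiction.
\end{proof}

\begin{prop}\label{dich}
Under the hypothesis of Theorem~\ref{main1}, let a blow--up sequence $\S^j_t$ converge to $\sqrt{-t}\,V\neq0$. Then one of the following holds.
\begin{itemize}
\item[(a)] $V$ is a connected shrinking cluster of multiplicity one, possibly without triple line, and the convergence is smooth.
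\item[(b)] $V=mS$, where $m\geq2$ and $S$ is a connected smooth embedded shrinker, and the triple lines $\G^j_t$ leave every compact subset of $\R^3\times(-\infty,0)$.
\end{itemize}
\end{prop}
\begin{proof}
The slices at good times $t$, dilated by $|t|^{-1/2}$, form an admissible sequence with $\sigma=1$ and limit $V$. By Proposition~\ref{cones} and Theorem~\ref{reg}, $V$ is a smooth cluster of multiplicity one near $\G^\infty$. By Lemma~\ref{conn} its support is connected. If $\G^\infty\neq\emptyset$, every component of $\spt V\setminus\G^\infty$ is therefore adjacent to $\G^\infty$ and has multiplicity one. Otherwise $V=mS$ with $S$ smooth and connected. Whenever the multiplicity is one, Theorem~\ref{reg} gives (a).

It remains to consider $V=mS$ with $m\geq2$. Suppose that $x_j\in\G^j_{t_j}$ and $(x_j,t_j)\to(x,t)$ with $t<0$. The triple line cannot meet $B_2(x)$ during time intervals of fixed length. Otherwise we could choose good times in them and obtain $\G^\infty\neq\emptyset$. So there are $\delta_j\to0$ with
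$$\G^j_{t_j-\delta_j}\cap B_2(x)=\emptyset .$$

We show that the triple line sweeps out a definite area in this short time. It is $(K,c)$--regular near $x$ for a fixed $c\leq1$. The corresponding arcs of $\G^j_{t_j}$ through $x_j$ subconverge uniformly to a bi--Lipschitz arc through $x$. The two halves of this arc meet $\partial B_{c/2}(x)$ in disjoint compact sets. Choose a smooth domain $\Omega\subset\partial B_{c/2}(x)$ which contains the first set and whose closure misses the second. There is $\eps_0>0$ such that, for large $j$ and $|v|<\eps_0$, the intersection number modulo two of $\G^j_s$ with $\Omega+v$ is $1$ at $s=t_j$ and $0$ at $s=t_j-\delta_j$. Hence $\partial\Omega+v$ meets the set
$$Q_j=B_1(x)\cap\bigcup_{s\in[t_j-\delta_j,t_j]}\G^j_s .$$
The vectors $v$ for which $\partial\Omega+v$ meets a given ball of radius $\varrho\leq1$ have volume at most $C\varrho^2$. So every covering of $Q_j$ by balls of radii $\varrho_i\leq1$ satisfies $\sum\varrho_i^2\geq c'>0$, with $c'$ independent of $j$.

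Let $\eps$ be given by Lemma~\ref{persist}, and consider the measures
$$\beta_j(B)=\int_{|s-t_j|<2\delta_j/\eps^2}\int_{\S^j_s\cap B}H^2 .$$
By~\eqref{diss}, $\beta_j(B_2(x))\to0$. At every $y\in Q_j$ the conclusion of Lemma~\ref{persist} fails with $r=\sqrt{\delta_j}$. So there is $\varrho\leq\sqrt{\delta_j}/\eps$ with $\beta_j(B_\varrho(y))>\eps\varrho^2$. Vitali's lemma now gives coverings of $Q_j$ with $\sum\varrho_i^2\leq25\beta_j(B_2(x))/\eps\to0$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{main1}}

We have to exclude case (b). For a flow defined for $t<0$ we use the rescaled flow $e^{\tau/2}\S_{-e^{-\tau}}$, which we denote by $\S_\tau$. Its normal velocity is $W=-H+\langle x,\nu\rangle/2$. We set
$$\rho=\frac{e^{-|x|^2/4}}{4\pi},\qquad\LL=\Delta-\tfrac12\langle x,\nabla\cdot\rangle,\qquad\|g\|_\tau=\int_{\S_\tau}|g|\rho,\qquad\DD(f)=\int_{\R^3}|Df|^2\rho\,dx .$$
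A function $g$ on the flow is \emph{caloric} if it is continuous, $\partial_\tau g=\LL g$ on the interfaces, and $\sum_i\partial_{\eta_i}g=0$ on $\G_\tau$. Here $\partial_\tau$ is the normal time derivative. In the original variables this is the heat equation.

The restriction of a smooth function on $\R^3$ satisfies the junction conditions. So, on a compact flow, linear theory~\cite{So} gives a caloric function with these initial values. On each interface it is $C^1$ in space up to the initial time, and smooth up to $\G$ afterwards. The maximum principle holds.

\begin{prop}\label{energy}
Let $g$ be caloric on a compact rescaled flow. Let $f=f_\tau$ minimize $\DD$ among the extensions of $g(\cdot,\tau)$ to $\R^3$. Then
$$\frac d{d\tau}\DD(f)=-\frac12\DD(f)-\sum_a\int_{E_a}|D^2f|^2\rho\,dx .$$
\end{prop}
\begin{proof}
In each phase $f$ is bounded and solves $\Delta_{\R^3}f=\langle x,Df\rangle/2$. Its derivatives grow at most polynomially. Near $\G$ a phase is a wedge with angle $2\pi/3$. Subtract from $f$ a smooth function with the same values on the two sides of the wedge. Let $d$ be the distance from $\G$ and $\theta$ the angle from the bisector. Then $d^{5/4}\cos(4\theta/3)$ is a barrier, so the difference is $O(d^{5/4})$. By scaled Schauder estimates, $f$ is $C^1$ up to $\G$ in each phase and $|D^2f|\leq Cd^{-3/4}$. This justifies the integrations by parts below.

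Let $\nu$ be the outer normal of $E_a$. Hadamard's formula for the minimal energy gives
$$\frac d{d\tau}\int_{E_a}|Df|^2\rho=\int_{\partial E_a}\bigl(2f_\nu\LL g-Wf_\nu^2+W|\nabla g|^2\bigr)\rho .$$
Bochner's formula gives
$$\int_{E_a}\bigl(|D^2f|^2+\tfrac12|Df|^2\bigr)\rho=\int_{\partial E_a}D^2f(Df,\nu)\rho .$$
On the interfaces we have
$$f_{\nu\nu}=-\LL g+Wf_\nu,\qquad D^2f(\nabla g,\nu)=\langle\nabla g,\nabla f_\nu\rangle-A(\nabla g,\nabla g).$$
Integrating by parts on each interface $M\subset\partial E_a$ and adding the identities, we obtain
$$\frac d{d\tau}\int_{E_a}|Df|^2\rho+\int_{E_a}\bigl(|D^2f|^2+\tfrac12|Df|^2\bigr)\rho=\int_{\partial E_a}\bigl(W|\nabla g|^2-A(\nabla g,\nabla g)\bigr)\rho+\sum_M\int_{\partial M}f_\nu\,\partial_\eta g\,\rho .$$

Now sum over the phases. Each interface appears twice, with opposite normals, so the terms with $W$ and $A$ cancel. At a point of $\G$, the relations $\sum\eta_i=0$ and $\sum\partial_{\eta_i}g=0$ show that there is a single vector $p\in\R^3$ whose projection on each of the three tangent planes is $\nabla g$. Any two of these planes span $\R^3$, so $Df=p$ at this point in all three phases. Hence the two values of $f_\nu$ at the edge of an interface are opposite, and the last terms cancel too.
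\end{proof}

Let $S$ be an oriented connected smooth shrinker, with signed distance $d_S$. We denote by $\chi_a^S$ the indicator function of the part of $\partial E_a$ where $Dd_S$ exists and $\langle\nu,Dd_S\rangle>0$, with $\nu$ the outer normal of $E_a$. If the cluster is close to $mS$, this function selects the sheets which have $E_a$ immediately below them.

\begin{lemma}\label{window}
There are $\eta\in(0,\frac1{20N})$ and $L>0$, depending only on $\Lambda$ and $N$, with the following property. Let $\S^j_\tau$, $\tau\in[0,L_j]$, $L\leq L_j\leq L+2$, be compact rescaled flows with $N$ phases, area ratios at most $\Lambda$ and bounded genus. Assume that
\begin{itemize}
\item the triple lines leave every compact set, and $\iint_{B_R}W^2\to0$ for every $R$;
\item the slices converge to $mS$, and at $\tau=0$ and $\tau=L_j$ they do so as varifolds.
\end{itemize}
Let $S_j\to S$ smoothly, with orientations, and put $\chi=\chi_a^{S_j}$. Let $f_j:\R^3\to[0,1]$ be smooth, with $\|f_j-\chi\|_0\leq\eta$. Then for large $j$ there is a smooth $f_j':\R^3\to[0,1]$ with
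$$\|f_j'-\chi\|_{L_j}\leq\eta/2,\qquad\DD(f_j')\leq\DD(f_j)/2 .$$
\end{lemma}
\begin{proof}
We drop the index $j$.

\emph{Step 1: $\chi$ is almost caloric.} We claim that, for any $L$ and any $\vartheta>0$, for large $j$ there is a caloric function $h$, with values in $[0,1]$, such that $\|h-\chi\|_\tau\leq\vartheta$ at $\tau=0$ and at $\tau=L_j$.

Fix a large $R'$. Let $X=Dd_S$, and let $\psi$ be a cutoff function with compact support in a tubular neighborhood of $S$. We take $\psi=1$ near $S\cap B_{R'}$ and $|D\psi|\leq2$ near $S$. Let $\phi:[-1,1]\to[0,1]$ be smooth, equal to $0$ on $[-1,-1+\delta]$ and to $1$ on $[1-\delta,1]$. Put
$$u=\langle\nu,X\rangle,\qquad\xi=\psi\,\phi(u)\quad\text{on }\partial E_a,$$
and $\xi=0$ on the other interfaces. There is no triple line in $\spt\psi$, so $\xi$ is smooth. Let $h$ be the caloric function with $h=\xi$ at $\tau=0$.

On $\spt\psi$, Lemma~\ref{gb} bounds $\iint|A|^2$. The slices converge as varifolds outside a set of times of measure $o(1)$. So the part of the flow in $\spt\psi$ where $|u|\leq1-\delta$ has space--time measure $o(1)$.

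We have $\partial_\tau(\rho\,d\mu)=-W^2\rho\,d\mu$ and $\partial_\tau\xi=-\psi\phi'(u)\langle\nabla W,X\rangle+O(|W|)$. Differentiate $\int(h-\xi)^2\rho$, and integrate by parts the terms with $\LL h$ and $\nabla W$. The terms on $\G$ cancel. After absorbing $|\nabla(h-\xi)|^2$ we obtain
\begin{equation}\label{hx}
\int_{\S_{L_j}}(h-\xi)^2\rho\leq\iint|\nabla\xi|^2\rho+C\iint_{\spt\psi}\bigl(W^2+|W|(1+|A|)\bigr).
\end{equation}
The last term tends to zero.

Since $\nabla u=AX^\top+O(1)$, putting $F(u)=(1-u^2)\phi'(u)^2$ we have
$$\iint|\nabla\xi|^2\rho\leq2\iint|\nabla\psi|^2\rho+4\iint_{\partial E_a}\psi^2F(u)(H^2-2\kappa)\rho+o(1).$$
The first term is as small as we wish, for large $j$, if $R'$ is large. The term with $H^2$ tends to zero, because $|H|\leq|W|+C$ and $F$ vanishes for $|u|\geq1-\delta$.

For the term with $\kappa$, let $\overline F=\frac12\int_{-1}^1F$ and
$$b(u)=\frac1{1-u^2}\int_{-1}^u(F-\overline F).$$
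The function $b$ is smooth, and $|b|+|b'|\leq2\overline F$ for $|u|\geq1-\delta$. The tensor $P=H\,\mathrm{Id}-A$ is divergence free and satisfies $PA=\kappa\,\mathrm{Id}$. As $\nabla X^\top=-uA+O(1)$,
$$\div\bigl(b(u)PX^\top\bigr)=\kappa\,(F(u)-\overline F)+O\bigl((|b|+|b'|)|A|\bigr).$$
Multiplying by $\psi^2\rho$ and integrating, we get
$$\Bigl|\iint_{\partial E_a}\psi^2F(u)\kappa\rho\Bigr|\leq C\overline F+o(1),$$
with $C$ independent of $\phi$. Since $(1-u^2)^{-1}$ is not integrable on $(-1,1)$, we can choose $\phi$ so that $\overline F$ is arbitrarily small.

So the left side of~\eqref{hx} can be made arbitrarily small. At the two end times, $\|\xi-\chi\|_\tau$ is bounded by the Gaussian area outside $B_{R'}$ plus $o(1)$, by varifold convergence. The claim follows.

\emph{Step 2: choice of the constants.} Let $g$ be the caloric function with initial values $f$, and let $v=g-h$. Then $|v|\leq1$, and $\|v\|_0\leq2\eta$ if $\vartheta\leq\eta$. Suppose that $L\geq1$ and $e^{-L/2}R\leq1$, and take $x\in\S_{L_j}\cap B_R$. Let $\rho'$ be the backward heat kernel centered at the corresponding point of the original flow, evaluated at $\tau=0$. It satisfies $(\rho')^2/\rho\leq Ce^{-|y|^2/8}$ with an absolute constant.

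The monotonicity formula holds with the weight $v^2$, since its terms on $\G$ cancel by the junction conditions. Hence
$$v(x)^2\leq\int_{\S_0}v^2\rho'\leq\Bigl(\int_{\S_0}v^4\rho\Bigr)^{1/2}\Bigl(\int_{\S_0}\frac{(\rho')^2}\rho\Bigr)^{1/2}\leq(C\Lambda\eta)^{1/2}.$$
We fix $\eta<\frac1{20N}$ so small that this gives $|v(x)|\leq1/8$. Then we fix $R$ such that the Gaussian area outside $B_R$ is at most $\eta/4$ for every slice. Finally we fix $L\geq1$ with $e^{-L/2}\leq\min\{1/R,1/16\}$.

\emph{Step 3: truncation.} Take $\vartheta=\eta/64$. At time $L_j$ we have $|h-\chi|\leq1/8$ outside a set of Gaussian area $\eta/8$. So $|g-\chi|\leq1/4$ outside a set of Gaussian area $3\eta/8$. Let $\Psi$ be the $2$--Lipschitz function equal to $0$ on $[0,1/4]$ and to $1$ on $[3/4,1]$. Then $\|\Psi(g)-\chi\|_{L_j}\leq3\eta/8$. By Proposition~\ref{energy}, the minimizing extension $\widehat f$ of $g(\cdot,L_j)$ satisfies
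$$\DD(\Psi(\widehat f))\leq4e^{-L/2}\DD(f)\leq\DD(f)/4 .$$
A mollification of $\Psi(\widehat f)$ is the required function.
\end{proof}

The next proposition is stated for limits of compact flows, as needed in Section~4.

\begin{prop}\label{nomult}
Let $\S^k_t$, $t\in[-1,0)$, be compact flows with $N$ phases and bounded area ratios and genus. Suppose that they converge smoothly, with multiplicity one, on compact subsets of $\R^3\times[-1,0)$ to a flow $\S_t$ with $\dist(0,\G_t)/\sqrt{-t}\to\infty$. Then it is impossible that every tangent flow of $\S_t$ at $(0,0)$ has the form $\sqrt{-t}\,mS$, with $m\geq2$ and $S$ a connected smooth shrinker.
\end{prop}
\begin{proof}
Suppose the contrary, and pass to the rescaled flows. By the monotonicity formula we can choose $\tau_i\in[i(L+1),i(L+1)+1]$ with $\int_{\S_{\tau_i}}W^2\rho\to0$. The measures $m S$ given by the tangent flows form a compact set. Let $m_iS_i$ be the one closest to $\S_{\tau_i}$, in a metric for weak convergence. By Lemma~\ref{gb} at good times and lower semicontinuity, the shrinkers $S_i$ have locally bounded $\int|A|^2$.

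Along a subsequence with $m_iS_i\to mS$, the slices with $\tau\in[\tau_i,\tau_{i+1}]$ converge to $mS$. By Lemma~\ref{cm}, both $S_i$ and $S_{i+1}$ converge smoothly to $S$. We can therefore orient the $S_i$ inductively so that these two limits always have the same orientation. Write $\chi_{a,i}=\chi_a^{S_i}$.

There is $i_0$ such that the following holds on $\S^k$, for all $i\geq i_0$ and $k\geq k_0(i)$. If $f:\R^3\to[0,1]$ is smooth and $\|f-\chi_{a,i}\|_{\tau_i}\leq\eta$, then there is a smooth $f':\R^3\to[0,1]$ with
$$\|f'-\chi_{a,i+1}\|_{\tau_{i+1}}\leq\eta,\qquad\DD(f')\leq\DD(f)/2 .$$
Indeed, otherwise we could choose counterexamples with $i\to\infty$ and $k=k(i)$ so large that Lemma~\ref{window} applies to them. Along such a sequence $\|\chi_{a,i}-\chi_{a,i+1}\|_{\tau_{i+1}}\to0$, and we would have a contradiction.

Take $i_0$ large. For each phase choose $f_a\in C_c^\infty(\R^3;[0,1])$ within $\eta/2$ of $\chi_{a,i_0}$ on $\S_{\tau_{i_0}}$. By smooth convergence, it is within $\eta$ of $\chi_{a,i_0}$ on $\S^k_{\tau_{i_0}}$ for large $k$. We iterate the previous step, and then let $i\to\infty$ with $k=k(i)$ large. This gives clusters $\S^{k(i)}_{\tau_i}$ which subconverge as varifolds to some $mS$, and functions $f_{a,i}$ with
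$$\|f_{a,i}-\chi_{a,i}\|\leq\eta,\qquad\DD(f_{a,i})\leq2^{i_0-i}\DD(f_a)\to0 .$$

Since the area ratios are bounded, the trace inequality of Meyers and Ziemer~\cite{MZ} and the Poincar\'e inequality give
$$\int_{\S\cap B_R}|f-c|\leq C_R\Lambda\int_{B_{2R}}|Df|\,dx$$
for these clusters, where $c$ is the mean of $f$ in $B_{2R}$. So, for large $i$, each $\chi_{a,i}$ is within $2\eta$ of a constant. It takes only the values $0$ and $1$, hence either $\|\chi_{a,i}\|\leq4\eta$ or $\|1-\chi_{a,i}\|\leq4\eta$. Put $G=\int_S\rho\geq1$. We have $\sum_a\|\chi_{a,i}\|\to mG\geq2$ and $4N\eta<1$. So the second alternative holds for some fixed $a$, along a subsequence.

Take $\psi$ and $X$ as in Lemma~\ref{window}, with $R'$ large. Then
$$\liminf_i\int_{\partial E_a}\psi\langle\nu,X\rangle\rho\geq mG-9\eta .$$
On the other hand, the sets $E_a$ subconverge in $L^1_{\rm loc}$ to a union of components of $\R^3\setminus S$. By the divergence theorem, the same integrals have a limit not larger than $G$. Hence $1\leq(m-1)G\leq9\eta$, a contradiction.
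\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Let $\TT$ be the set of the shrinkers $V$ given by the tangent flows at $(x_0,T)$. It is the limit set of the rescaled flow, so it is compact and connected. All its elements have the same Gaussian area, and we may assume that they are nonzero. By Proposition~\ref{dich} we can write $\TT=\TT_a\cup\TT_b$, according to the two cases.

The set $\TT_b$ is closed. Indeed, each of its elements has a point of density at least $2$ in $\overline B_2$, while the elements of $\TT_a$ have density at most $3/2$ everywhere.

The set $\TT_a$ is closed too. Suppose that $V_j\in\TT_a$ converge to $mS\in\TT_b$. A diagonal argument and Proposition~\ref{dich}(b) show that the triple lines of $V_j$ leave every compact set. By Lemma~\ref{gb} and lower semicontinuity, the $V_j$ have locally bounded $\int|A|^2$. Then Lemma~\ref{cm} gives $m=1$, which is absurd.

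So one of the two sets is empty. If $\TT=\TT_b$, Proposition~\ref{dich}(b) gives $\dist(x_0,\G_t)/\sqrt{T-t}\to\infty$. This contradicts Proposition~\ref{nomult}, applied to a constant sequence. Hence $\TT=\TT_a$.
\end{proof}

\begin{cor}
Under the hypothesis of Theorem~\ref{main1}, suppose that $\sqrt{T-t}\,|H|\to0$ uniformly near $x_0$ as $t\to T$. Then the flow converges smoothly near $x_0$.
\end{cor}
\begin{proof}
A nonempty tangent shrinker has $H=0$, hence $x^\perp=0$, so it is a cone. Being a smooth cluster, it is a plane or a $\Y$, and Theorem~\ref{reg} applies.
\end{proof}

\section{Proof of Theorem~\ref{main2}}

We first classify the limits which can occur.

\begin{prop}\label{rigid}
A connected shrinking cluster with bounded area ratios, whose triple line is a straight line $\ell$, is a $\Y$.
\end{prop}
\begin{proof}
The cluster consists of three connected surfaces $M_1,M_2,M_3$ with boundary $\ell$. We number the three phases so that $\partial E_3=M_1\cup M_2$, and cyclically.

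\emph{Step 1: each $\overline E_a$ contains a stable shrinker.} Take $a=3$. In the connected open set $\R^3\setminus M_3$, minimize the Gaussian perimeter among the sets $G$ with $E_2\subset G\subset\R^3\setminus E_1$. The set $E_2$ has finite Gaussian perimeter, so a minimizer exists.

Away from $\ell$, the obstacles have minimal boundaries, which are area minimizing in small balls. Taking the union with $E_2$, or removing $E_1$, therefore does not increase the perimeter of a competitor in a small ball. So $G$ is locally minimizing without constraint. Its boundary is a nonempty smooth shrinker in $\overline E_3$, properly embedded in $\R^3\setminus\ell$, with finite Gaussian area.

Let $C$ be a component of this boundary. By the maximum principle, either $C\subset E_3$, or $C$ is $M_1\setminus\ell$ or $M_2\setminus\ell$. In every case the variations towards one side of $C$ are admissible. Hence
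$$Q(\varphi)=\int_C\Bigl(|\nabla\varphi|^2-\bigl(|A|^2+\tfrac12\bigr)\varphi^2\Bigr)\rho\geq0$$
for all compactly supported $\varphi\geq0$. Since $Q(|\varphi|)=Q(\varphi)$, this holds for all $\varphi$.

\emph{Step 2: $C$ is a half--plane.} Let $p\not\equiv0$ be a linear function which vanishes at $0$ and on $\ell$. As $\LL p=-p/2$,
$$0\leq Q(p\varphi)=\int_C\bigl(|\nabla\varphi|^2-|A|^2\varphi^2\bigr)p^2\rho .$$
Use cutoff functions $\varphi$ which vanish near $\ell$ and near infinity. Since $|p|\leq c\dist(\cdot,\ell)$ and the Gaussian area is finite, $\int p^2|\nabla\varphi|^2\rho\to0$. So $p|A|=0$, and $C$ is flat. It is a component of $\Pi\setminus\ell$, for a plane $\Pi$ through the origin.

The set $C$ cannot properly contain an open half--plane $\{q>0\}\cap\Pi$, with $q$ linear. Otherwise $q_+$, which satisfies $Q(q_+)=0$, would minimize $Q$ and so be smooth in $C$. Therefore $\ell\subset\Pi$, and $C$ is a half--plane bounded by $\ell$ which does not contain the origin.

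If $0\notin\ell$ there is only one such half--plane. It would lie in $\overline E_1\cap\overline E_2\cap\overline E_3=\ell$, which is absurd. So $0\in\ell$.

\emph{Step 3: conclusion.} We claim that one of the $M_i$ is a half--plane. This is clear unless the three half--planes just found lie in the open phases. In that case they divide $\R^3$ into three wedges, each containing one $M_i$, and one of the wedges has angle at most $2\pi/3$.

Choose independent linear functions $p,q$ vanishing on $\ell$, with $p\geq\dist(\cdot,\ell)/2$ on this wedge. On the corresponding $M_i$, the function $w=q/p$ is bounded and satisfies $\div(\rho p^2\nabla w)=0$. With the same cutoff functions as before,
$$\int\rho p^2\varphi^2|\nabla w|^2\leq4\int\rho p^2w^2|\nabla\varphi|^2\to0 .$$
So $w$ is constant, and $M_i$ is a half--plane.

By the $120$ degrees condition, the other two surfaces are tangent along $\ell$ to half--planes, which are shrinkers since $0\in\ell$. By unique continuation they coincide with these half--planes.
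\end{proof}

We can now prove the second main result.

\begin{proof}[Proof of Theorem~\ref{main2}]
Theorem~\ref{main1} applies at every point. By hypothesis, any nonempty limit of blow--ups of the curves $\G_t$ is a single straight line. Fix $x_0\in\G_T$. If some tangent flow at $(x_0,T)$ has a triple line, it is a static $\Y$ by Proposition~\ref{rigid}. Then the flow converges smoothly near $x_0$, by Theorem~\ref{reg}. So it is enough to show that such a tangent flow exists.

Suppose that it does not. Then $\dist(x_0,\G_t)/\sqrt{T-t}\to\infty$. Since $x_0\in\G_T$, there are $t_k\to T$ with $\lambda_k=\dist(x_0,\G_{t_k})\to0$. By Theorem~\ref{main1}, the blow--up sequence $\S^k_t$ with scales $\lambda_k$ subconverges smoothly, with multiplicity one, to $\sqrt{-t}\,S$. The shrinker $S$ is smooth and has no triple line. The rescaled times $(t_k-T)/\lambda_k^2$ tend to $0$, and the rescaled curves $\G_{t_k}$ subconverge to a line $\ell$ at distance $1$ from the origin.

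By upper semicontinuity, the Gaussian density of the flow $\sqrt{-t}\,S$ satisfies $\Theta(y,0)\geq3/2$ for $y\in\ell$. By scaling, the same holds on the open half--plane $P=\{sy:s>0,\ y\in\ell\}$. Let $\Pi$ be the plane containing $P$. Choose $y\in P$ at which the restriction of $\Theta(\cdot,0)$ to $P$ is approximately continuous.

Again by upper semicontinuity, every tangent flow of $\sqrt{-t}\,S$ at $(y,0)$ has density at least $\Theta(y,0)$ at all the points of $\Pi\times\{0\}$. By the equality case of the monotonicity formula it is invariant under the translations of $\Pi$, see~\cite{W3}. So it is the static plane $\Pi$, with integer multiplicity $m=\Theta(y,0)\geq3/2$. Hence $m\geq2$. This contradicts Proposition~\ref{nomult}, applied to the flows $\S^k_t-y$.

Thus the flow converges smoothly near every point of the compact set $\G_T$. At the remaining points there is no triple line near time $T$, and Theorem~\ref{main1} gives the last statement.
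\end{proof}

\begin{Remark}
Proposition~\ref{energy} requires no assumption on the triple line, and its proof works in every dimension. The restriction to surfaces comes from the Gauss--Bonnet theorem, which we used to bound $\int|A|^2$, and from the compactness results based on this bound. The chord--arc condition enters the proof of Theorem~\ref{main1} only through the results of Section~2.
\end{Remark}

\end{document}
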